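\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}

\begin{document}

\title{Conway functions of four-component links cannot be recognized}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1962, Fox asked for a characterization of the multivariable Alexander polynomials of links. We prove that for every $\mu\ge 4$, no algorithm decides whether a given Laurent polynomial is the Alexander polynomial, or the Conway function, of a $\mu$-component link. To do so, we build a Hermitian determinantal model for a class of four-component links. One cofactor of this model is determined by the polynomial up to a collection of units, whose exponents are made to satisfy an arbitrary Diophantine system.
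\end{abstract}

\maketitle

\section{Introduction}

The Alexander polynomials of knots have been known since the work of Seifert~\cite{Sei}: they are the symmetric Laurent polynomials with value $\pm1$ at $1$. An ordered oriented link $L\subset S^3$ with $\mu\ge2$ components has an Alexander polynomial $\Delta_L\in\Z[t_1^{\pm1},\dots,t_\mu^{\pm1}]$, defined up to a sign and a monomial. (We write $\doteq$ for equality up to such a unit.) Torres~\cite{Tor} showed that it is symmetric and computed its restrictions to $t_i=1$, and Fox~\cite{Fox} asked for a characterization of the polynomials that occur.

The published work on this problem mostly concerns two components. The conditions of Torres are sufficient when the linking number is $0$ or $\pm1$, by results of Levine~\cite{Lev} and Bailey~\cite{Bai}. Hillman~\cite{Hil} showed that they are insufficient for linking number $6$, and Platt~\cite{Pla} did so for all linking numbers other than $0,\pm1,\pm2$. Bailey and Nakanishi~\cite{Nak} also described Alexander matrices by means of surgery. These descriptions involve matrices of unbounded size, so they provide no test that can be applied to a given polynomial.

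The Conway function $\nabla_L(t_1,\dots,t_\mu)\doteq\Delta_L(t_1^2,\dots,t_\mu^2)$ is a canonical representative of this invariant~\cite{Con,Har}. Benheddi and Cimasoni~\cite{BC} expressed it as a normalized determinant attached to a rectangular diagram, and identified it with the Euler characteristic of link Floer homology. In particular, the Conway functions of links can be listed by a computer.

\medskip

We show that the remaining polynomials cannot be listed. Hence Fox's problem has no effective solution for four or more components.

\begin{theorem}\label{main}
Let $\mu\ge4$, and let $E\subset\Z$ be recursively enumerable. There is a family $\nabla_a\in\Z[a][t_1^{\pm1},\dots,t_\mu^{\pm1}]$, of degree at most two in $a$, with the following properties.
\begin{enumerate}[(i)]
\item If $a\in E$, then $\nabla_a$ is the Conway function of a $\mu$-component link in $S^3$.
\item If $a\in\Z\setminus E$, then no link $L$ in $S^3$ satisfies $\nabla_L\doteq\nabla_a$.
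\end{enumerate}
In particular, no algorithm decides whether a Laurent polynomial in $\mu$ variables is the Conway function, or the Alexander polynomial, of a link.
\end{theorem}

One step of our argument resembles the method of~\cite{BC}. There, one builds a determinantal model adapted to the problem, compares two expressions up to a monomial, and removes this monomial using the symmetry $t\mapsto t^{-1}$. We apply a similar comparison to a \emph{cofactor} of a Hermitian model, restricted to each branch of a reducible surface. A cofactor is not symmetric, and only its norm is prescribed. The symmetry now removes the even part of the undetermined units but leaves their exponents free. These exponents are the unknowns of our Diophantine system.

The surgery techniques below go back to~\cite{Lev,Bai,Nak}. The device of reading $z^2$ from $m^z$ modulo $(m-1)^3$ was used by Dong~\cite{Don} for linear equations with monomial constraints.

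\medskip

In Section~\ref{sec:model}, we construct the model and relate a family of realization problems to a norm equation. In Section~\ref{sec:dioph}, we encode Diophantine systems in this equation, which settles the case of four-variable Alexander polynomials. Section~\ref{sec:more} treats larger $\mu$, the sign of the Conway function, and link Floer homology.

\section{A Hermitian model for four-component links}\label{sec:model}

A bar denotes the involution inverting all the variables, and $N(f)=f\bar f$. We call $f$ \emph{symmetric} if $\bar f=f$ and \emph{antisymmetric} if $\bar f=-f$. For a matrix, $M^*=\bar M^T$.

\subsection{Rectangular diagrams and the Torres formula}

We first recall the model of~\cite[Section 2]{BC}. The Fox matrix of a rectangular diagram has a column for each vertical segment, and a row for each horizontal line separating two consecutive horizontal segments. An entry vanishes if the segment misses the line. Otherwise it equals $\prod_kt_k^{\varphi_k}$, where $\varphi_k$ counts algebraically the intersections of $L_k$ with the line, to the left of the segment. For $\mu\ge2$, deleting a column that belongs to $L_j$ leaves a determinant $\doteq(t_j-1)\Delta_L$.

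Set $\ell_i=\prod_{j\ne i}t_j^{\lk(L_i,L_j)}$. The following formula of Torres~\cite{Tor} can be read from this matrix.

\begin{lemma}\label{torres}
If $\mu\ge3$, then $\Delta_L|_{t_i=1}\doteq(\ell_i-1)\,\Delta_{L\setminus L_i}$.
\end{lemma}

\begin{proof}
Add a zero row at the top and at the bottom, and take differences of consecutive rows. The new rows are indexed by the horizontal segments and add up to zero. Delete one row and one column belonging to $L_j$, with $j\ne i$; the determinant is $\doteq(t_j-1)\Delta_L$.

At $t_i=1$, the row of a horizontal segment of $L_i$ has two nonzero entries, located at its ends. The matrix is therefore block triangular, and one block is the corresponding matrix of $L\setminus L_i$. The other block is cyclic. After multiplying its columns by their orientation signs, each row contains two monomials with opposite signs, whose ratio records the passages of the segment under the other components. Its determinant is thus $\doteq\ell_i-1$.
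\end{proof}

We also use the fact that $\Delta_L(1,1)=\pm\lk(L_1,L_2)$ when $\mu=2$~\cite{Tor}.

\subsection{The reference link}

From now on, the components are called $W,V,Y,U$, with variables $w,v,y,x$. Put
\[
\Lambda=\Z[w^{\pm1},v^{\pm1},y^{\pm1},x^{\pm1}],\qquad t=wv,\qquad \nu=N(1-t).
\]
Consider the chain formed by an unknot $Y$ and two of its meridians $W$ and $V$, with $\lk(W,Y)=\lk(V,Y)=1$. Its exterior is $X_c=P\times S^1$, where the pair of pants $P$ has boundary loops $w,v,t$ and the circle represents $y$. Let $L_0$ be the split union of this chain with an unknot $U$, and let $X_0$ be its exterior. Tildes denote universal abelian covers.

We shall use equivariant linking numbers~\cite{Bla}. Let $\alpha,\alpha'$ be disjoint $1$-cycles of $\wt X_0$ whose classes are $\Lambda$-torsion, and let $\partial C=f\alpha$ with $f\neq0$. Then
\[
\lk(\alpha,\alpha')=f^{-1}\sum_{h\in H_1(X_0)}(C\cdot h\alpha')\,h
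\]
is well defined, linear in $\alpha$ and Hermitian. Modulo $\Lambda$, it depends only on the homology classes. We extend it to cycles with coefficients in the fraction field, and compute self-linking numbers with framings. The same definition applies to $\wt X_c$.

Fix disjoint framed curves $\gamma$ and $\delta$ representing the commutators $[w,t]$ and $[x,t]$, together with their lifts.

\begin{lemma}\label{ref}
\begin{enumerate}[(a)]
\item The module $H_2(\wt X_0)$ is free on the splitting sphere. A class $d\in H_1(\wt X_0)$ meets this sphere in $(1-x)b(d)$, up to a fixed unit, where $b\colon H_1(\wt X_0)\to\Lambda$ has image $(1-w,1-v,1-y)$ and kernel $\Lambda\gamma\cong\Lambda/(1-y)$. Moreover $b(\delta)=1-t$.
\item Every $d\in H_1(\wt X_0)$ satisfies
\[
(1-t)\,d=b(d)\,\delta+\big((1-t)\beta+(1-x)p\big)\gamma
\]
for some $\beta,p\in\Lambda$, where $\beta$ does not involve $x$ and $\beta\gamma$ is the image of $d$ in $H_1(\wt X_c)$.
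\item For one choice of sign in $q=\pm(1-w)(1-v)$, we have $\lk(\gamma,\gamma)\equiv\theta\pmod\Lambda$, where
\[
\rho=yq-\bar q\qquad\text{and}\qquad\theta=\rho/(1-y)=\bar\theta\,.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The space $X_0$ is homotopy equivalent to $X_c\vee S^1\vee S^2$. We have $H_2(\wt X_c)=0$, while $H_1(\wt X_c)=H_1(\wt P)$ is free on $\gamma$ over $\Z[w^{\pm1},v^{\pm1}]$, with $y$ acting trivially. Write $e_g$ for the lift of a loop $g$, and define $b(d)$ as the coefficient of $e_x$ in $d$. The remaining part of $d$ is a chain coming from $X_c$, with boundary $(1-x)b(d)$. This gives (a).

The commutator $[g,h]$ has class $\langle g,h\rangle=(1-h)e_g-(1-g)e_h$. The module $H_1(\wt X_0)$ is generated by $\gamma$, $\delta$, $\langle x,w\rangle$ and $\langle x,y\rangle$, and the last three vanish in $H_1(\wt X_c)$. Point (b) follows from
\[
(1-t)\langle x,w\rangle=(1-w)\delta-(1-x)\gamma,\qquad(1-t)\langle x,y\rangle=(1-y)\delta\,.
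\]

Finally, $(1-y)\gamma$ bounds a vertical annulus in $\wt P\times\mathbb{R}$. Hence $(1-y)\lk(\gamma,\gamma)\equiv\pm\gamma\cdot\gamma$ modulo $1-y$, the intersection being taken in $\wt P$. Let $\alpha$ be an arc of $P$ joining the boundary circles $w$ and $v$. Up to units, $\gamma=\langle w,v\rangle$ equals $(1-w)(1-v)\alpha$ in $H_1(\wt P,\partial\wt P)$. Also $\gamma\cdot\alpha\doteq1-t$, since the loop $w$ crosses $\alpha$ once and the loop $t$ misses it. Thus $\gamma\cdot\gamma\doteq(1-w)(1-v)(1-t)$. As this element is antisymmetric, it equals $\pm(q-\bar q)$. We conclude by observing that $\theta=(q-\bar q)/(1-y)-q$.
\end{proof}

\subsection{Definition of the model}

Let $d=d_1\cup\dots\cup d_n$ be a framed link in $X_0$, disjoint from $\gamma$ and $\delta$, whose components are null-homologous. Choose lifts, and let $b$ be the column vector with entries $b_j=b(d_j)$. The cycles $d_j-b_j(1-t)^{-1}\delta$ are torsion, so they have a Hermitian linking matrix $M$.

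\begin{definition}
We set $\displaystyle\Gamma_d=(1-x)(1-y)\det\begin{pmatrix}0&b^*\\ b&M\end{pmatrix}$.
\end{definition}

This determinant depends only on $b$ and on the restriction of the form $M$ to the space $K$ of row vectors $k$ with $kb=0$.

\begin{proposition}\label{model}
If surgery on $d$ turns $(S^3,L_0)$ into $(S^3,L)$, then $\Delta_L\doteq\Gamma_d$.
\end{proposition}

\begin{proof}
The polynomial $\Delta_L$ is the order of the first homology of the universal abelian cover of the exterior of $L$. We compute it over the localization $R$ of $\Lambda$ at a prime of height one. By Lemma~\ref{ref}(a), we have $H_1(\wt X_0)\otimes R=Re\oplus R\gamma$ with $b(e)=1$.

Let $X^\circ$ be the exterior of $d$ in $X_0$, with the induced cover, and let $m_j$ be the meridian of $d_j$. In the exact sequence
\[
H_2(\wt X_0)\longrightarrow\bigoplus_j\Lambda m_j\longrightarrow H_1(\wt X^\circ)\longrightarrow H_1(\wt X_0)\longrightarrow0\,,
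\]
the sphere maps to a unit times $(1-x)\sum_j\bar b_jm_j$. Therefore $H_1(\wt X^\circ)\otimes R$ is generated by $e$, $\gamma$ and the $m_j$, subject to this relation and to one expressing $(1-y)\gamma$ in terms of the $m_j$. Surgery kills the $n$ framing curves $f_j$, which gives a square presentation matrix.

Eliminate $\gamma$ over the fraction field, and write $f_j=b_je+\sum_lM'_{jl}m_l$. Up to a unit, the determinant of the presentation is $\Gamma_d$ with $M'$ in place of $M$. On $K$, both matrices compute the linking numbers of the torsion cycles $\sum_jk_jd_j$. So the two determinants agree.
\end{proof}

Suppose that $M=A+\theta\kappa\kappa^*$, with $A$ Hermitian and invertible and $\kappa$ a column vector. The formula for the inverse of a rank one perturbation gives
\begin{equation}\label{expand}
\Gamma_d=-(1-x)\det(A)\big(H\,(1-y+\rho J)-\rho\,N(B)\big)\,,
\end{equation}
where $H=b^*A^{-1}b$, $J=\kappa^*A^{-1}\kappa$ and $B=b^*A^{-1}\kappa$.

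\subsection{The norm equation}

Given nonzero symmetric elements $F,g\in\Z[w^{\pm1},v^{\pm1},x^{\pm1}]$, define
\[
\Delta(F,g)=(1-x)\,\nu^2\big((1-y)F-\rho\,\nu g\big)\,.
\]
Consider the rings $\cA=\Z[[w-1,v-1]]$ and $\cS_0=\cA[[\xi]]$. We embed $\Z[w^{\pm1},v^{\pm1},x^{\pm1}]$ in $\cS_0$ by setting
\[
x=1+\nu\xi\,.
\]
The involution extends to $\cS_0$ by $\bar\xi=-\xi/x$.

\begin{proposition}\label{norm}
\begin{enumerate}[(a)]
\item If $g\equiv N(B)\pmod F$ for some $B\in\Lambda$, then $\Delta(F,g)$ is the Alexander polynomial of a link.
\item If $L$ is link homotopic to $L_0$ and $\Delta_L\doteq\Delta(F,g)$, then there are $B\in\cS_0$ and a unit $\varepsilon\in\cS_0$ such that $\nu^3g\equiv\varepsilon N(B)\pmod F$.
\end{enumerate}
\end{proposition}

\begin{proof}
\textbf{(a)} Write $N(B)-g=FJ$, so that $J$ is symmetric. Any Hermitian matrix over $\Lambda$ has the form $T+T^*+D$ with $D$ integral and diagonal, and $T+T^*=(T+I)^*(T+I)-T^*T-I$. Hence there are signs $\eta_j$ and elements $p_j,r_j\in\Lambda$ such that
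\[
\begin{pmatrix}F&B\\ \bar B&J\end{pmatrix}=\sum_j\eta_j\begin{pmatrix}\bar p_j\\ \bar r_j\end{pmatrix}\begin{pmatrix}p_j&r_j\end{pmatrix}.
\]

Choose disjoint framed curves $k_j\subset X_0$ with lifts of class $p_j\delta+r_j\gamma$. The linking matrix of the cycles $k_j-p_j\delta$ differs from $\theta rr^*$ by a Hermitian matrix over $\Lambda$. Clasping $k_j$ with $k_l$ along a suitable path adds any prescribed $\pm h$, with $h$ a monomial, to the entry $(j,l)$, and its conjugate to the entry $(l,j)$. Changing framings adds integers to the diagonal. We may thus assume that this linking matrix is exactly $\theta rr^*$.

Next, choose small disjoint discs, each meeting $W$ and $V$ once positively, and missing $Y$, $U$, $\delta$ and the curves $k_l$. Let $T_j$ be the genus one surface obtained by plumbing the framing band of $k_j$ with an annulus along the boundary of the $j$th disc, orthogonal to that disc. Let $d_j=\partial T_j$, framed by $\eta_j$. The discs compress the surfaces $T_j$ in $S^3$, so $d$ is a trivial link, and surgery on it yields $S^3$.

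With suitable lifts and orientations, $d_j$ is homologous to $(1-t)k_j$ inside the preimage of $T_j$. The surfaces $T_j$ are disjoint from each other and from their push-offs. It follows that
\[
b=(1-t)^2p,\qquad M=\operatorname{diag}(\eta_j)+\theta\kappa\kappa^*,\qquad\kappa=(1-t)r\,.
\]
By~\eqref{expand} and Proposition~\ref{model}, the resulting link has polynomial
\[
(1-x)\big(\nu^2F\,(1-y+\rho\nu J)-\rho\nu^3N(B)\big)=\Delta(F,g)\,.
\]

\smallskip

\textbf{(b)} The link $L$ is obtained from $L_0$ by self-crossing changes, hence by $\pm1$-surgery on a trivial link $d$ with null-homologous components. Apply Lemma~\ref{ref}(b) to each $d_j$, to get vectors $\beta$ and $p$, and put $\kappa_0=(1-t)\beta+(1-x)p$.

Let $M_c$ be the linking matrix of $d$ in $\wt X_c$. The Hermitian matrix $A_c=M_c-\theta\beta\beta^*$ has entries in $\Lambda$. The entries of $(1-y)M_c$ are intersection numbers of chains, so we can specialize them to $w=v=1$, where $\rho$ vanishes. This shows that $A_c|_{w=v=1}$ is the linking matrix of $d$ in the infinite cyclic cover of the solid torus $S^3\setminus Y$. At $y=1$, it becomes the linking matrix in $S^3$, which has determinant $\pm1$.

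Similarly, $A'=\nu M-\theta\kappa_0\kappa_0^*$ has entries in $\Lambda$, because $(1-t)d_j-b_j\delta$ is homologous to $\kappa_{0,j}\gamma$. Setting $x=1$ in these entries amounts to filling in $U$. Since $\delta$ is null-homologous in $\wt X_c$, we get
\[
A'=\nu A_c+br^*+rb^*+e\,bb^*+A''\,,
\]
where $r$ is a vector over $\Lambda$, $e\in\Lambda$ is symmetric, and the Hermitian matrix $A''$ is divisible by $1-x$. The three terms containing $b$ vanish on $K$. We may therefore compute $\Gamma_d$ with $A+\theta\kappa\kappa^*$ in place of $M$, where
\[
A=A_c+A''/\nu,\qquad\kappa=\kappa_0/(1-t)\,.
\]
As $1-x=-\nu\xi$, both have entries in $\cS=\cS_0[[y-1]]$, and $A\equiv A_c\pmod\xi$ is invertible over $\cS$. By~\eqref{expand}, there is a unit $\varepsilon\in\cS$ such that
\begin{equation}\label{compare}
\nu^2\big((1-y)F-\rho\nu g\big)=\varepsilon\big(H\lambda-\rho N(B)\big),\qquad\lambda=1-y+\rho J\,,
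\end{equation}
with $H,J,B\in\cS$.

The element $\rho$ vanishes to order three at the origin, so $\cS_0\to\cS/(\lambda)$ is an isomorphism. It respects the involutions, because $\lambda=(1-y)(1+\theta J)$ is associated with $\bar\lambda$. In this quotient, $1-y=-\rho J$. Moreover $\rho\neq0$ there, since $\rho(1-qJ)=q-\bar q$. Dividing~\eqref{compare} by $-\rho$ gives $\nu^2(JF+\nu g)=\varepsilon N(B)$ in $\cS_0$.
\end{proof}

\subsection{Identification of the link homotopy class}

Under mild conditions, the homotopy assumption in Proposition~\ref{norm}(b) follows from the polynomial.

\begin{lemma}\label{homotopy}
Assume the following.
\begin{enumerate}
\item[$(H1)$] Both $F|_{w=1}$ and $F|_{v=1}$ are coprime to $m-1$, for every monomial $m\neq1$ in their variables.
\item[$(H2)$] The polynomial $g|_{x=1}$ is not divisible by $w-v$.
\end{enumerate}
If $\Delta_L\doteq\Delta(F,g)$, then $L$ or its mirror image is link homotopic to $L_0$.
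\end{lemma}

\begin{proof}
Write $\Delta=\Delta(F,g)$. Its restrictions are
\begin{align*}
\Delta|_{w=1}&\doteq(1-x)(1-v)^4(1-y)\,F|_{w=1}\,,\\
\Delta|_{v=1}&\doteq(1-x)(1-w)^4(1-y)\,F|_{v=1}\,,\\
\Delta|_{y=1}&\doteq(1-x)(1-w)(1-v)(1-t)^7g\,.
\end{align*}
None of them is divisible by $(1-x)^2$. Lemma~\ref{torres} and $(H1)$ show that each of $W$ and $V$ links exactly one component, with linking number $\pm1$. They also show that $Y$ links some component.

It cannot happen that $U$ and another component $K$ link each other and nothing else. Indeed, Lemma~\ref{torres} would make both $\ell_K-1$ and $\Delta_{L\setminus K}$ divisible by $1-x$. This excludes $\lk(W,V)\ne0$, since $Y$ and $U$ would then form such a pair. So each of $W$ and $V$ links either $Y$ or $U$.

If $\lk(Y,U)\ne0$, then $\Delta_{Y\cup U}\neq0$, and two applications of Lemma~\ref{torres} give $\Delta|_{w=v=1}\ne0$, which is false. Hence $\lk(Y,U)=0$, and one of $W,V$ links $Y$. The other one cannot link $U$, as this would again give an excluded pair. Thus both link $Y$, and $U$ links nothing. By $(H2)$, we have $\ell_Y\neq(w/v)^{\pm1}$. After taking the mirror image if necessary, $L$ has the linking numbers of $L_0$.

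For a three-component link with vanishing linking numbers, the coefficient of $z^4$ in the Conway polynomial is the square of the triple linking number~\cite{Coc}. The polynomial of $W\cup V\cup U$ is $\Delta|_{y=1}/(t-1)$, which vanishes to order more than three at $(1,1,1)$. So this triple linking number is zero.

We now use Milnor's results~\cite{Mil}. A three-component link with linking numbers $1,1,0$ is link homotopic to the chain, so we may assume that $W\cup V\cup Y$ is the chain. The link homotopy class of $L$ is then determined by the conjugacy class of $U$ in the Milnor group of the chain. The commutator subgroup of this group is generated by $[w,v]$, and $U$ represents $[w,v]^k$, where $\pm k$ is the triple linking number above. Hence $k=0$, and $L$ is link homotopic to $L_0$.
\end{proof}

\section{Diophantine equations and norms}\label{sec:dioph}

We now choose $F$ and $g$. Put $\Lambda_2=\Z[w^{\pm1},v^{\pm1}]$ and $\cA_\Q=\Q[[w-1,v-1]]$, and let $\fm$ be the ideal $(w-1,v-1)$. Both $\cA$ and $\cA_\Q$ are factorial.

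\subsection{Congruences between units}

Let $E\subset\Z$ be recursively enumerable. By the theorem of Davis, Putnam, Robinson and Matiyasevich~\cite{Mat}, it is the set of values of $a$ for which a certain polynomial equation has an integer solution.

Adding unknowns, we reduce to linear equations, one of which is $z_1=a$, and to equations $z_i=z_j^2$. Homogenize them with a new unknown $z_0$ subject to $z_0^2=1$. This does not affect solvability, because $z$ can be replaced by $-z$. Finally, rewrite $z_iz_0=z_j^2$ as $(z_i+z_0)^2-(z_i-z_0)^2=4z_j^2$, with new unknowns for $z_i\pm z_0$. We obtain a system
\[
\tag{$\cE_a$}\sum_{p=0}^rL_{fp}z_p=0\,,\qquad\sum_{p=0}^rQ_{fp}z_p^2=D_f\qquad(1\le f\le s)
\]
which is solvable in integers if and only if $a\in E$. Here $Q_{fp}$ and $D_f$ are integers, and $L_{fp}\in\Z[a]$ has degree at most one. Adding idle unknowns and trivial equations, we assume that $r+1$ and $s$ are odd.

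Consider the set of labels
\[
I=\{O\}\cup\{Z_p,Z'_p\}_{0\le p\le r}\cup\{R_{fpk}\}_{1\le f\le s,\ 0\le p\le r,\ 1\le k\le3}\,.
\]
Its cardinality $n=1+(r+1)(2+3s)$ is even. Choose vectors
\[
A_p=(-1,\sigma_p),\qquad A'_p=(-2,\sigma'_p),\qquad\alpha_f=(1,\sigma''_f)
\]
whose second coordinates are multiples of $8$. The following pairs of labels are called \emph{ties}, and each has a direction.
\[
\begin{array}{c|ccccc}
\text{tie}&O,Z_p&O,Z'_p&Z_p,Z'_p&Z_p,R_{fpk}&Z'_p,R_{fpk}\\ \hline
\text{direction}&A_p&A'_p&A_p-A'_p&k\alpha_f-A_p&k\alpha_f-A'_p
\end{array}
\]
The slopes of these directions and of the $\alpha_f$ are distinct nonzero linear forms in the parameters $\sigma$. We choose the parameters so that all these slopes are distinct and nonzero.

Number the ties by integers $e>s$, and let $\alpha_e$ be a primitive vector in the direction of the tie $e$. The first coordinates in the table have absolute value between $1$ and $5$. Hence $\alpha_e\equiv(1,0)\pmod2$ for every $e$, including $e\le s$. Let $m_e\in\Lambda_2$ be the monomial with exponent vector $\alpha_e$, and put $s_e=m_e^{1/2}-m_e^{-1/2}\in w^{1/2}\Lambda_2$.

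To each $e$, we attach a congruence on a family $(\tau_i)_{i\in I}$:
\[
\tag{$C_e$}\sum_{i\in I}c_{ei}\,\tau_i\equiv0\pmod{(m_e-1)^{k_e}}\,.
\]
For a tie $e$ between $i$ and $j$, we take $k_e=1$ and the left-hand side is $\tau_i-\tau_j$. For $e=f\le s$, we take $k_f=3$ and the left-hand side is
\[
\sum_{p,k}c_{fpk}\,\tau_{R_{fpk}}-D_f\,s_f^2\,\tau_{R_{f01}}\,,\qquad(c_{fp1},c_{fp2},c_{fp3})=Q_{fp}(1,-2,1)+L_{fp}(-5,8,-3)\,.
\]

\begin{lemma}\label{units}
\begin{enumerate}[(a)]
\item If $a\in E$, then the congruences $(C_e)$ have a solution in $\Lambda_2$ consisting of monomials.
\item Suppose that they have a solution in $\cA_\Q$ consisting of units, that the $N(\tau_i)$ are all congruent modulo $\fm^3$, and that $\tau_O$ and the $\tau_{Z_p}$ are units of $\cA$. Then $a\in E$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $l=\log m_f$. If $\tau_{R_{fpk}}\equiv\exp(kz_pl)\pmod{\fm^3}$ for all $p$ and $k$, then the left-hand side of $(C_f)$ is congruent modulo $\fm^3$ to
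\begin{equation}\label{taylor}
2\Big(\sum_pL_{fp}z_p\Big)\,l+\Big(\sum_pQ_{fp}z_p^2-D_f\Big)\,l^2\,.
\end{equation}

For (a), let $z$ solve $(\cE_a)$. Give the labels $O,Z_p,Z'_p,R_{fpk}$ the monomials with exponent vectors $0$, $z_pA_p$, $z_pA'_p$, $kz_p\alpha_f$. The congruences for the ties clearly hold. The left-hand side of $(C_f)$ is a Laurent polynomial in $m_f$, and by~\eqref{taylor} it vanishes to order three at $m_f=1$.

For (b), divide all the $\tau_i$ by $\tau_O$. The ties connect $I$, so every $\tau_i$ now has constant term $1$. Expand $\log\tau_i$ in the coordinates $\log w$ and $\log v$, on which the involution acts by $-1$. Since $N(\tau_i)\equiv1\pmod{\fm^3}$, the quadratic part vanishes. Identify the linear part with a vector $\lambda_i\in\Q^2$.

For each tie between $i$ and $j$, the vector $\lambda_i-\lambda_j$ is parallel to its direction. In particular $\lambda_{Z_p}=z_pA_p$, and $z_p$ is an integer because $\tau_{Z_p}\in\cA$ and $A_p$ is primitive. The two ties joining $Z'_p$ to $O$ and $Z_p$ have different directions, so they force $\lambda_{Z'_p}=z_pA'_p$. In the same way, $\lambda_{R_{fpk}}=kz_p\alpha_f$. Now $(C_f)$ says that~\eqref{taylor} vanishes, so $z$ solves $(\cE_a)$.
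\end{proof}

\subsection{The polynomials $F$ and $g$}

Identify $I$ with $\{1,\dots,n\}$. We gather all the congruences into the weights
\[
\omega_i=w^{1/2}\sum_e\nu^e\,c_{ei}\,s_e^{-k_e}\,,
\]
which lie in the fraction field of $\Lambda_2$. The elements $m_e-1$ are pairwise coprime, and coprime to $\nu$. Hence $(C_e)$ holds if and only if $\sum_i\omega_i\tau_i$ has no pole along $m_e=1$. Set
\[
\Pi=\prod_e(m_e-1)^{k_e},\qquad\varphi=4\nu\,(t-t^{-1})\,N(\Pi),\qquad X=x-x^{-1}\,.
\]
Then $\Pi\omega_i\in\Lambda_2$, while $\varphi$ and $X$ are antisymmetric. Define
\[
F=\prod_{j=1}^n(X-j\varphi),\qquad P_i(X)=\prod_{j\ne i}(X-j\varphi),\qquad h_i=P_i(i\varphi)\,,
\]
and
\[
g=F+\sum_{i=1}^nN(\omega_i)\,\bar h_i\,P_i(X)\,.
\]
Since $n$ is even, $F$ and $g$ are symmetric Laurent polynomials. The first is independent of $a$, and the second has degree at most two in $a$. At $X=i\varphi$, the value of $g$ is $N(h_i\omega_i)$.

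These polynomials satisfy $(H1)$. Indeed, if $(H1)$ failed at $w=1$, then $x-x^{-1}=j\varphi(1,v)$ would hold along a nonconstant curve $x=\zeta u^k$, $v=\zeta'u^l$, with $\zeta,\zeta'$ roots of unity. If $l=0$, only the right-hand side is constant in $u$. If $l\ne0$, the right-hand side is nonconstant with coefficients divisible by $4$, whereas the left-hand side is constant or has unit coefficients. The case $v=1$ is identical.

They also satisfy $(H2)$. The polynomial $g|_{x=1}$ is the product of $\varphi^n$ with an element of $\Lambda_2$ whose value at $(1,1)$ is $n!$, and neither factor is divisible by $w-v$.

The next lemma allows us to recover an element from its norm.

\begin{lemma}\label{rigid}
Let $f_i=(1-t)^3h_i\omega_i\in\Lambda_2$. If $B\in\cA_\Q$ and $N(B)$ is a unit multiple of $N(f_i)$, then $B$ is a unit multiple of $f_i$. For $i=O$ and $i=Z_p$, the same holds in $\cA$.
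\end{lemma}

\begin{proof}
By unique factorization, it is enough to show that $f_i\ne0$ and that each of its prime factors is associated with its conjugate.

Let $e_0$ be the first index with $c_{e_0i}\ne0$, and let $T$ be the set of the other such indices. A label occurs in at most one congruence with $e\le s$, so $T$ consists of ties. Write $c_{e_0i}s_{e_0}^{-k_{e_0}}=c\,s_{e_0}^{-k}$, where $k$ is odd and positive and $c\in\Z[s_{e_0}^2]$ has nonzero constant term $c_0$. Up to a monomial with half-integer exponents, $f_i$ is the product of a nonzero integer, of powers of $t-1$, $t+1$ and the $m_e-1$, and of
\[
\Sigma=c\prod_{e\in T}s_e+s_{e_0}^k\sum_{e\in T}\pm\nu^{e-e_0}\prod_{e'\in T\setminus\{e\}}s_{e'}\,.
\]
The prime factors of all the terms other than $\Sigma$ have the required property.

We have $\bar\Sigma=\pm\Sigma$, so conjugation permutes the prime factors of $\Sigma$. It preserves their lowest homogeneous parts up to sign. The lowest part of $\Sigma$ is $c_0$ times a product of primitive, pairwise non-proportional linear forms. In $\cA_\Q$, distinct prime factors of $\Sigma$ therefore have non-proportional lowest parts, and the permutation is trivial. If $i$ is $O$ or $Z_p$, then $e_0$ is a tie and $c_0=\pm1$. In that case no prime factor in $\cA$ has a constant lowest part, and the same argument applies in $\cA$.
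\end{proof}

\subsection{Realization of $\Delta(F,g)$}

\begin{proposition}\label{four}
The polynomial $\Delta(F,g)$ is the Alexander polynomial of a four-component link if and only if $a\in E$.
\end{proposition}

\begin{proof}
Assume that $a\in E$, and let $\tau_i$ be the monomials of Lemma~\ref{units}(a). Put
\[
B=\sum_i\omega_i\tau_i\,P_i(X)\,.
\]
The coefficient of $X^{n-1}$ is $\sum_i\omega_i\tau_i$, which lies in $\Lambda_2$ by the congruences $(C_e)$. The other coefficients are $\Lambda_2$-combinations of the $\varphi\omega_i$. Hence $B\in\Lambda_2[X]$. At $X=i\varphi$, we have $N(B)=N(h_i\omega_i\tau_i)=g$. Thus $F$ divides $N(B)-g$, and Proposition~\ref{norm}(a) provides the link.

Conversely, assume that $\Delta(F,g)$ is realized. Mirror images have the same Alexander polynomial up to units. By Lemma~\ref{homotopy} and Proposition~\ref{norm}(b), there are $B\in\cS_0$ and a unit $\varepsilon\in\cS_0$ with
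\begin{equation}\label{normeq}
\nu^3g\equiv\varepsilon N(B)\pmod F\,.
\end{equation}

We restrict this congruence to the branches of $F=0$. As $4$ divides $\varphi$, the series
\[
x_i=i\varphi/2+\sqrt{1+i^2\varphi^2/4}
\]
lies in $\cA$. It satisfies $x_i-x_i^{-1}=i\varphi$ and $\bar x_i=x_i^{-1}$, and $\xi_i=(x_i-1)/\nu$ belongs to $\fm^3$. The substitution $\xi=\xi_i$ is therefore a homomorphism $\cS_0\to\cA$ which commutes with the involutions and kills $F$. Let $B_i$ and $\varepsilon_i$ be the images of $B$ and $\varepsilon$. Then~\eqref{normeq} becomes $N(f_i)=\varepsilon_iN(B_i)$.

By Lemma~\ref{rigid}, we can write $B_i=f_i\tau_i$, where $\tau_i$ is a unit of $\cA_\Q$, and a unit of $\cA$ if $i$ is $O$ or $Z_p$. The norms $N(\tau_i)=\varepsilon_i^{-1}$ are congruent modulo $\fm^3$, since all the $\xi_i$ lie in $\fm^3$.

It remains to check the congruences $(C_e)$. The element $X'=X/\nu=\xi(1+x^{-1})$ satisfies $\cA_\Q[[X']]=\cA_\Q[[\xi]]$. So $B$ is a power series in $X'$, and $B_i$ is its value at $X'_i=i\varphi/\nu\in\fm$. Divided differences of powers are polynomials in the nodes. Hence
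\[
\sum_i\frac{B_i}{\prod_{j\ne i}(X'_i-X'_j)}=\nu^{n-1}(1-t)^3\sum_i\omega_i\tau_i
\]
belongs to $\cA_\Q$. It follows that $\sum_i\omega_i\tau_i$ has no pole along any of the curves $m_e=1$. All the congruences $(C_e)$ hold, and Lemma~\ref{units}(b) gives $a\in E$.
\end{proof}

\section{More components and link Floer homology}\label{sec:more}

We first pass to an arbitrary number of components, and restore the sign.

\begin{proof}[Proof of Theorem~\ref{main}]
Consider $\Delta_a=(1-x)^{\mu-4}\Delta(F,g)$ as a polynomial in $\mu$ variables, the last $\mu-4$ of which do not occur. Adding a meridian to $U$ multiplies the Alexander polynomial by $1-x$. So $\Delta_a$ is realized when $a\in E$.

Conversely, let $L$ realize $\Delta_a$, and let $K$ be one of its last $\mu-4$ components. For each component $K'\ne U$, the restriction of $\Delta_a$ to $t_{K'}=1$ is nonzero and independent of $t_K$. By Lemma~\ref{torres}, $K$ links no component other than $U$. Thus $\ell_K=x^k$ and $x^k-1$ divides $\Delta_a$, which forces $k=\pm1$ by $(H1)$. Deleting these components one at a time leaves a link with polynomial $\Delta(F,g)$, so $a\in E$ by Proposition~\ref{four}.

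Now let $G$ be the result of squaring all the variables in $\nu^2(F-\theta\nu g)$, and put
\[
\nabla_a=(x-x^{-1})^{\mu-3}(y-y^{-1})\,G\,.
\]
This is a Laurent polynomial which agrees up to a unit with $\Delta_a(t_1^2,\dots,t_\mu^2)$. This proves (ii). It also satisfies $\overline{\nabla}_a=(-1)^\mu\nabla_a$, as does every Conway function. Hence the link constructed for $a\in E$ has Conway function $\pm\nabla_a$.

Both signs occur. Taking the mirror image multiplies the Conway function by $(-1)^{\mu-1}$, and reversing a component inverts its variable and changes the sign~\cite{Har}. We use the first operation if $\mu=4$, and reverse one of the added meridians if $\mu>4$. This proves (i). The last assertion follows by choosing $E$ non-recursive.
\end{proof}

By the main theorem of~\cite{BC}, the graded Euler characteristic of link Floer homology equals $\prod_k(t_k^{1/2}-t_k^{-1/2})\,\nabla_L(t_1^{1/2},\dots,t_\mu^{1/2})$. Moreover, there are finitely many rectangular diagrams of each size, and the model of~\cite{BC} computes their Conway functions. Theorem~\ref{main} therefore has the following consequences.

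\begin{corollary}
Let $\mu\ge4$.
\begin{enumerate}[(a)]
\item No algorithm decides whether a given polynomial is the graded Euler characteristic of the link Floer homology of a $\mu$-component link.
\item The size of the smallest rectangular diagram realizing a given $\mu$-variable Conway function is not bounded by any computable function of that Conway function.\qed
\end{enumerate}
\end{corollary}

Taking $E=\Z\setminus\{0\}$ also gives a polynomial $\nabla_0$ which is not a Conway function, although it is congruent to one modulo every positive integer.

\medskip

Our construction needs all four variables. The variable $y$ is eliminated to obtain the norm equation, $x$ separates the branches, and $w$ and $v$ provide infinitely many directions for the congruences. We make no claim about the decidability of Fox's problem for two or three components.

\end{document}
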